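\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\length}{length}
\newcommand{\RG}{R\Gamma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
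\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}

\begin{document}

\title{The Deligne--Milnor formula with singular total space and with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a flat local complete intersection over a trait of mixed characteristic, smooth outside one point. We show that its Milnor number exceeds the total dimension of its vanishing cycles by the largest Betti number, in a fixed degree, of the link of a one-parameter deformation of $X$. The excess is zero exactly when $X$ is regular. We also prove a Milnor formula with coefficients in any constructible complex. Both results come from a formula for the variation of the Swan conductor, which we prove by tilting.
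\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the \emph{vanishing cycles of arithmetic schemes}. The Deligne--Milnor formula computes their total dimension when the total space is regular and the coefficients are constant. We remove each of these two hypotheses. No assumption is made on the monodromy.

\ssec{The Deligne--Milnor formula}

\sssec{}
Let $S=\Spec A$, where $A$ is a complete discrete valuation ring with fraction field $K$ of characteristic $0$, uniformizer $\pi$, and algebraically closed residue field $k$ of characteristic $p>0$. Let $\Lambda$ be a finite field of characteristic $\ell\ne p$. For a complex $\Phi$ of representations of the inertia group, put $\dimtot\Phi=\chi(\Phi)+\Sw(\Phi)$, both terms being alternating sums.

\sssec{}\label{setting}
Let $X$ be a flat local complete intersection of finite type and relative dimension $n$ over $S$, smooth outside a closed point $x$ of the special fiber. Let $\Phi_x$ be its complex of vanishing cycles at $x$, whose total dimension is the same with $\bF_\ell$ or $\bQ_\ell$ coefficients. Put
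$$
\mu(X,x)=\length\underline{\mathrm{Ext}}^1(\Omega^1_{X/S},\cO_X)_x,
\qquad
\delta(X,x)=\mu(X,x)-(-1)^n\dimtot\Phi_x .
$$
Deligne conjectured in \cite[Exp.~XVI]{SGA7} that $\delta(X,x)=0$ when $X$ is regular.

\sssec{}
The closest earlier results are the following.
\begin{itemize}
\item Deligne treated equal characteristic, the case $n=0$, and ordinary quadratic points. The case $n=1$ follows from \cite{Bl,Or03}.
\item Beraldo and Pippi proved the conjecture for unipotent monodromy in \cite{BP22}, and in general in \cite{BP24}. They have also announced a proof of Bloch's conductor formula for all regular schemes.
\item Over a perfect field, Saito \cite{Sa17} proved a Milnor formula with constructible coefficients, by constructing the characteristic cycle.
\item In mixed characteristic, Kato and Saito \cite{KS} proved a conductor formula with coefficients in terms of Swan classes. Saito \cite{Sa22} defined micro-supports, and Ooe \cite{Oo} defined a characteristic cycle for sheaves of rank one on arithmetic surfaces.
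\end{itemize}

\ssec{Singular total spaces}

\sssec{}
Without regularity the formula fails: for $x_1x_2=\pi^c$ one has $\delta=c-1$. A \emph{deformation} of $(X,x)$ is a flat morphism of finite type $t:\cX\to\bA^1_S$, together with an $S$-isomorphism between the henselization of $X$ at $x$ and that of $t^{-1}(0)$ at a closed point, still called $x$. The first local cohomology group of $\cX$ at $x$ that can be nonzero is $H^{n+2}_x$. It is the group $H^{n+1}$ of the link, that is, of the punctured henselization.

\begin{mainthm}\label{thmA}
In the situation of \ref{setting}, we have
$$
\mu(X,x)=(-1)^n\dimtot\Phi_x+\max_{\cX}\ \dim H^{n+2}_x(\cX,\bF_\ell),
$$
where $\cX$ runs over the deformations of $(X,x)$. Moreover:
\begin{enumerate}
\item $\delta(X,x)=0$ if and only if $X$ is regular at $x$;
\item if $X$ is cut out in a smooth $S$-scheme by a regular sequence with one member in $\fm_x^m$, $m\ge2$, then $\delta(X,x)\ge(m-1)^{n+2}$. This bound is attained for all $m$, $n$ and $p$.
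\end{enumerate}
\end{mainthm}

\begin{rmk}
Over $\mathbb C$, the number corresponding to $\delta$ is the Milnor number of the total space, by the formula of L\^e and Greuel \cite[\S5]{Lo}. Theorem \ref{thmA} is an arithmetic version of that formula. Its proof does not use \cite{BP22,BP24}, so it also gives another proof of Deligne's conjecture in mixed characteristic.
\end{rmk}

\ssec{Coefficients}

\sssec{}\label{tests}
Let $P$ be smooth over $S$ of relative dimension $d$, let $\cF\in D^b_c(P,\Lambda)$, and fix $1\le r\le d$. Let $J$ be the $r$-th fiber power of $T^*(P/S)$ over $P$. A tuple of functions $f=(f_1,\dots,f_r)$ gives a section $df$ of $J$. In Section \ref{ssec:defs} we define a closed subset $\Sigma\subseteq J$, which controls local acyclicity relative to $\cF$. We also define a cycle $\CC_r(\cF_K)$ on $J_K$, derived from the characteristic cycle of $\cF_K$ and equal to it for $r=1$.

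A \emph{test} is a closed point $x\in P_k$ together with a tuple $f$ defined near $x$ and vanishing at $x$, such that $X=V(f)$ satisfies:
\begin{itemize}
\item[(i)] $X$ is regular of codimension $r$ at $x$, and is transversal there to a micro-support of $\cF$ in the sense of \cite{Sa22};
\item[(ii)] $x$ is isolated in $X\cap df^{-1}(\Sigma)$.
\end{itemize}
For $\cF=\Lambda$, these are Deligne's hypotheses. Let $\Sigma_a$ be the irreducible components of $\Sigma$ that lie in $J_k$, have codimension $d+1-r$ in $J$, and contain $df(x)$ for some test.

\begin{mainthm}\label{thmB}
There is a unique cycle $\CC_r(\cF)=\overline{\CC_r(\cF_K)}+\sum_a m_a[\Sigma_a]$, with $m_a\in\bQ$, such that for every test
\begin{equation}\label{eq:B}
-\dimtot\Phi_x(\cF|_X)=\big(\CC_r(\cF)\cdot df|_X\big)_x .
\end{equation}
Here the vanishing cycles are taken for $X\to S$.
\end{mainthm}

\begin{rmk}
For $r=1$ we get a cycle on $T^*(P/S)$, and \eqref{eq:B} has the shape of Saito's formula. The vertical part can be nonzero, see \ref{example}. We do not prove that the $m_a$ are integers, and we do not treat non-isolated characteristic points.
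\end{rmk}

\ssec{Varying the conductor}

\sssec{}
In equal characteristic, Deligne and Saito deform the singularity and apply the Deligne--Laumon theorem \cite{La}, which describes the Swan conductor in a family of curves. Here the ``curve'' is $S$, and there is no base for it to move over. We imitate the geometric generic point of the missing base by a tower of covers of $\bA^1_S$. The completion of the tower is a ring of Witt vectors, as in the work of Fargues and Fontaine \cite{FF}. Our main tool, Theorem \ref{thm:main}, is the analogue of the Deligne--Laumon formula for this tower.

\sssec{}
To prove it, we pass to a $\bZ_p$-extension of $K$ and tilt. The tower becomes a punctured disc with an action of $\bZ_p$. A Lefschetz formula of the kind proved by Huber \cite{Hu01} gives the trace of each automorphism as a sum over the ends of a curve. The averages of these local terms are Swan conductors, by the theory of the field of norms \cite{Wi}.

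\ssec{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prel} introduces towers and proves the two trace computations.
\item Section \ref{sec:var} proves Theorem \ref{thm:main} and applies it to families of vanishing cycles.
\item Sections \ref{sec:A} and \ref{sec:B} prove Theorems \ref{thmA} and \ref{thmB}.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

\ssec{Conventions}

\sssec{}
Cohomology is \'etale, with coefficients in $\Lambda$ unless stated otherwise. A complex is \emph{finite} if its total cohomology is finite-dimensional. The valuation of $\bar K$ is normalized by $\ord\pi=1$. For a complex $\cG$ on a henselian trait with algebraically closed residue field, put
$$a(\cG)=\dimtot\cG_{\bar\eta}-\chi(\cG_s).$$

\sssec{}
We use three theorems of Gabber, for excellent schemes on which $\ell$ is invertible.
\begin{itemize}
\item[(G1)] If $i$ is the inclusion of a regular divisor in a regular scheme, its class gives $i^!\Lambda\simeq\Lambda(-1)[-2]$ \cite[Exp.~XVI]{ILO}.
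\item[(G2)] If $(W,w)$ is a strictly local complete intersection, then $H^j_w(W)=0$ for $j<\dim W$; see \cite[Theorem 1.1.1]{CS}.
\item[(G3)] An affine open subscheme of a strictly local scheme $W$ has no cohomology in degrees $>\dim W$ \cite[Exp.~XV]{ILO}.
\end{itemize}

\sssec{}\label{countable}
The ring $A$ is a filtered union of complete subrings $A'$ with uniformizer $\pi$ and \emph{countable} algebraically closed residue field. Any finite collection of schemes of finite type, morphisms and constructible complexes descends to such an $A'$. The map $A'\to A$ is regular and faithfully flat. So base change along it preserves lengths, local cohomology at closed points, vanishing cycles and their Swan conductors, and it detects universal local acyclicity. Whenever we use a tower below, we first descend the objects at hand in this way. Thus we assume $k$ countable in all statements about towers.

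\ssec{Towers}

\sssec{}
Let $R=A\{t\}$ be the henselization of $A[t]$ at $(\pi,t)$, and $D=\Spec R$. Let $o$ be the closed point, $T=V(t)\simeq S$, and $v$ the generic point of $V(\pi)$. A \emph{horizontal point} is a closed point $y\ne T_K$ of $D_K$. It is cut out by the minimal polynomial $Q_y$ of an element $\alpha\in\bar K^\times$ with $\ord\alpha>0$. Its \emph{degree} is $\deg y=\ord Q_y(0)$.

\sssec{}
A \emph{step} is a map $A\{t\}\to A\{t'\}$ with $t=t'^eu$, where $e\ge1$ and $u$ is a unit. It is finite flat of degree $e$. A \emph{tower} is a sequence of steps $R=R_0\to R_1\to\cdots$, with $R_i=A\{t_i\}$, such that the valuation ring $V=\varinjlim R_i/\pi$ has algebraically closed fraction field $\kappa$. Every finite extension of $\mathrm{Frac}\,k\{t\}$ is the reduction of a step, and $k$ is countable. So every step extends to a tower. Put
$$D_i=\Spec R_i,\qquad R_\infty=\varinjlim R_i,\qquad U=\Spec R_\infty[1/t].$$
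The completed localization of $R_\infty$ at $(\pi)$ is the discrete valuation ring $A_v=W(\kappa)\otimes_{W(k)}A$. Let $S_v$ be its spectrum and $K_v$ its fraction field. Let $\bar t\in V$ be the reduction of $t$, and $C$ the $\bar t$-adic completion of $\kappa$.

A step \emph{splits} a finite set $B$ of horizontal points if it is \'etale over $B$ and all points above $B$ have degree one. A tower splits $B$ if some $D_i\to D$ does.

\begin{lem}\label{lem:split}
\emph{(1)} Every finite set $B$ of horizontal points is split by some step.

\emph{(2)} If $\deg y=1$, then $R_\infty[1/\pi]/Q_y$ is an algebraically closed field.
\end{lem}

\begin{proof}
(1) Let $y\in B$ have degree $m>1$, and let $\alpha$ be a root of $Q_y$. Choose a uniformizer $\varpi$ of $K(\alpha)$, with Eisenstein polynomial $E$. Then $\alpha=\varpi^mu(\varpi)$, where $u\in A[t']$ and $u(0)$ is a unit. Consider the steps $t=t'^m(u+\lambda E)$ for $\lambda\in A$. For $\beta\neq0$, the pencil of polynomials $t'^m(u+\lambda E)-\beta$ has no multiple base point, since $0$ is the only multiple root of $t'^mE$. By Bertini's theorem, the step is \'etale over $B$ for general $\lambda$. The degrees of the points above a point of $B$ add up to its degree, and $t'=\varpi$ is a point of degree one above $y$. So the number of points has grown while the total degree has not. Now iterate.

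(2) Each $R_i/Q_y$ is a discrete valuation ring with uniformizer $t_i$, finite over $A$. Their union is a henselian valuation ring whose reduction modulo $\pi$ is $V/\bar t^{\,c}$ for some $c\geq1$. Its completed fraction field is therefore perfectoid with tilt $C$. It is algebraically closed by \cite[Proposition 3.8]{Sc12}, and we conclude by Krasner's lemma.
\end{proof}

\begin{lem}\label{lem:purity}
Let $W$ be an excellent $D$-scheme in which $V(t)$ is a regular Cartier divisor, and let $\cG$ be lisse near $V(t)$. Then
$\varinjlim\RG(W\times_DD_i,\cG)\simeq\RG(W\times_DU,\cG)$.
In particular, $\RG(W\times_DU)=\Lambda$ if $W$ is strictly local and $W\to D$ is local.
\end{lem}

\begin{proof}
The scheme $W\times_DD_i$ is regular along $V(t_i)\simeq V(t)$. By (G1), its cohomology with support there is $\RG(V(t),\cG)(-1)[-2]$. A step of degree $e$ acts on this complex by multiplication by $e$. Infinitely many of the degrees are divisible by $\ell$, so the colimit vanishes.
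\end{proof}

\ssec{A trace formula on analytic curves}

\sssec{}
We use Berkovich curves over $C$, and refer to \cite{BPR} for their structure. A curve is \emph{wide open} if it has no compact component and is the complement, in a smooth projective curve, of finitely many disjoint closed discs and $C$-points. Punctured discs count as annuli. Let $\sigma$ be an automorphism of a wide open curve $Z$ with no fixed $C$-point, such that every point of type 2 has a finite orbit.

\sssec{}
Suppose that $\sigma$ preserves an open annulus and its orientation, and let $s$ be a coordinate on it. The function $\sigma^*s/s-1$ has no zero, so its absolute value is a constant times $|s|^j$ for some $j\in\bZ$. This absolute value does not depend on $s$: a change of coordinate preserves $|s_1/s_2-1|$ for two points on the same circle. Hence $j$ depends only on the orientation, and changes sign with it.

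Let $\epsilon$ be an end of $Z$, or a tangent direction at a point of type 2, fixed by $\sigma$. Write $j_\epsilon(\sigma)$ for this integer, computed on a small annulus with $|s|$ decreasing along $\epsilon$.

\begin{lem}\label{lem:lef}
We have $\Tr(\sigma,H^*_c(Z,\bQ_\ell))=\sum_\epsilon j_\epsilon(\sigma)$, the sum being over the ends of $Z$ fixed by $\sigma$.
\end{lem}

\begin{proof}
By semistable reduction, there is a finite set of points of type 2 (the vertices) whose complement consists of open discs and finitely many open annuli (the edges). Add their orbits, the branch points of the enlarged skeleton, and the midpoints of the edges joining two vertices. The set of vertices is now stable under $\sigma$, and no edge is flipped. The edges contribute $0$ to the trace. A vertex $w$, together with the discs attached to it, is an affinoid with good reduction. Its cohomology is that of the projective residue curve $\tilde Z_w$, minus the points given by edges.

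If $\sigma$ fixes $w$, we claim that
\begin{equation}\label{eq:vertex}
\Tr(\sigma,H^*(\tilde Z_w,\bQ_\ell))=\sum_{\epsilon}\big(j_\epsilon(\sigma)+1\big),
\end{equation}
where $\epsilon$ runs over the fixed points in $\tilde Z_w(k)$, that is, the fixed directions at $w$. To compute $j_\epsilon$, take for $s$ a lift of a uniformizer $\tilde s$ at $\epsilon$.

If $\sigma$ acts nontrivially on $\tilde Z_w$, then $j_\epsilon+1$ is the order of $\sigma^*\tilde s-\tilde s$, and \eqref{eq:vertex} is the Lefschetz formula. Suppose that it acts trivially. Choose $c\in C$ such that $|c|$ is the maximum of $|\sigma^*\varphi-\varphi|$ over topological generators $\varphi$ of the ring of power-bounded functions on the affinoid. Then $0<|c|<1$, and $(\sigma^*-1)/c$ reduces to a nonzero rational vector field $\theta$ on $\tilde Z_w$. The reduction of $(\sigma^*s-s)/c$ is $\theta(\tilde s)$, so $j_\epsilon+1=\ord_\epsilon\theta$. These orders add up to $\chi(\tilde Z_w)$, which proves \eqref{eq:vertex}.

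On a disc stable under $\sigma$, the function $\sigma^*s-s$ has constant absolute value, so $j_\epsilon=-1$. Thus $w$ contributes the sum of the $j_\epsilon$ over its fixed edges. An edge joining two vertices occurs twice, with opposite signs. Only the ends remain.
\end{proof}

\ssec{Swan conductors and fields of norms}

\sssec{}
Let $\tilde K\subset K(\mu_{p^\infty})$ be the $\bZ_p$-extension of $K$, with group $\Gamma$ and field of norms $k((z))$. Let $E$ be $K$ or $K_v$, and let $E'/E$ be a finite Galois extension. The group $\Pi_E=\Gal(E'\tilde K/E)$ acts faithfully on the field of norms of $E'\tilde K$. This is a field of Laurent series, in a variable $s$, over the residue field of $E$. Its completed perfection is the tilt of the completion of $E'\tilde K$ \cite[\S4]{Wi}. For $\sigma\ne1$, put $j_E(\sigma)=\ord_s(\sigma s/s-1)$.

Brauer characters are extended by zero to the $\ell$-singular elements, and Haar measures have total mass one.

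\begin{lem}\label{lem:norms}
Let $\rho$ be a virtual $\Lambda$-representation of $\Gal(E'/E)$ of rank $0$, with Brauer character $b$. Then $\int_{\Pi_E}b(\sigma)j_E(\sigma)\,d\sigma=-\Sw\rho$.
\end{lem}

\begin{proof}
The support of $b$ is compact and avoids $1$, so $j_E$ is bounded on it. Let $E'_m$ be the finite layers of $E'\tilde K/E'$. The rings of integers of $E'_m$ and of the field of norms are equivariantly isomorphic modulo the $c_m$-th powers of their maximal ideals, where $c_m\to\infty$ \cite[\S2]{Wi}. So for large $m$, on the support of $b$, the function $-j_E$ is the Swan character of $E'_m/E$. The integral is then the definition of $-\Sw\rho$.
\end{proof}

\section{Variation of the conductor}\label{sec:var}

This section proves the formula from which both main theorems follow.

\ssec{The statement}

Let $B$ be a finite set of horizontal points, and let $\iota:D^\circ=D_K\smallsetminus B\to D$ be the inclusion. Let $\bar\eta$ be a geometric generic point of $D$.

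\begin{thm}\label{thm:main}
Let $\cG\in D^b_c(D,\Lambda)$ be lisse on $D^\circ$, and fix a tower that splits $B$. Then $\RG(U,\cG)$ is finite, and
\begin{equation}\label{eq:main}
\chi(U,\cG)-\chi(\cG_o)=a(\cG|_T)-a(\cG|_{S_v})-\sum_{y\in B}\deg(y)\big(\chi(\cG_{\bar\eta})-\chi(\cG_{\bar y})\big).
\end{equation}
\end{thm}

The proof occupies Sections \ref{ssec:red}--\ref{ssec:end}.

\ssec{Reductions}\label{ssec:red}

\sssec{}
We may enlarge $\Lambda$ and replace $D$ by any $D_i$. So we assume that all points of $B$ have degree one. The theorem holds for sheaves concentrated at $o$, at $v$, or at a point of $B$, using Lemma \ref{lem:split}(2) in the last case. It holds for $\Lambda$ by Lemma \ref{lem:purity}. By d\'evissage, it remains to treat $\iota_!\cL$ for a local system $\cL$ on $D^\circ$.

The inertia group at $y\in B$ acts on $\cL$ through a cyclic quotient. Its Jordan--H\"older constituents are characters of order prime to $\ell$. We first construct an example for each such character.

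\begin{lem}\label{lem:kummer}
Let $y\in B$ and let $\psi$ be a character of the inertia group at $y$. After replacing $D$ by some $D_i$, there is a local system $\cK_{y,\psi}$ on $D^\circ$ such that:
\begin{itemize}
\item its inertia representation at $y$ is the sum of $\psi$ and a trivial representation;
\item it is unramified at the other points of $B$;
\item Theorem \ref{thm:main} holds for $\iota_!\cK_{y,\psi}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $e$ be the order of $\psi$, and $A'$ the ring of integers of $K'=K(\mu_e)$. By Lemma \ref{lem:split}(2), we may assume that the residue field of $y$ contains $K'$. Then $y$ splits in $D'=D_{A'}$ into points of degree one over $A'$. Let $Q'$ be the equation of one of them, and put
$$W=\Spec A'\{t\}[s]/(s^e-Q').$$
Modulo $t$ this equation is Eisenstein. So $W$ and its base changes $W_i$ along the tower are regular and local, and $\RG(W\times_DU)=\Lambda$ by Lemma \ref{lem:purity}.

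The direct image of $\Lambda$ on $D'$ is a sum of sheaves $\cK'_\phi$, indexed by the characters $\phi$ of $\mu_e$. The left side of \eqref{eq:main} vanishes for each of them. We evaluate the right side on their sum, with valuations normalized for $A'$. The restrictions of $W$ to the traits $T$ and $S_v$ of $D'$ are normal; for $S_v$ this follows from the regularity of the $W_i$. So the conductor--discriminant formula gives
$$\big(e\ord(e)+e-1\big)-e\ord(e)-(e-1)=0 .$$
The right side for $\cK'_\phi$ depends only on the order of $\phi$. The same computation applies to all divisors of $e$, so by induction it vanishes for each $\phi$.

Finally, push $\cK'_\phi$ forward to $D$. This adds the same number, the valuation of the discriminant of $A'/A$, to $a(\cdot|_T)$ and to $a(\cdot|_{S_v})$. It leaves the other terms unchanged. Restricting to $D^\circ$ gives $\cK_{y,\psi}$ for a suitable $\phi$.
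\end{proof}

\sssec{}\label{virtual}
Fix a torsor over $D^\circ$, under a finite group $G$, that trivializes $\cL$ and the $\cK_{y,\psi}$ for all constituents $\psi$ of $\cL$. Subtracting these sheaves and constant sheaves from $\cL$, we obtain a virtual local system $\cL_0$. Its Brauer character $b$ vanishes at $1$ and on the inertia groups of all points of $B$. It suffices to prove that $\RG(U,\iota_!\cL)$ is finite and that
\begin{equation}\label{eq:goal}
\chi(U,\iota_!\cL_0)=\Sw(\cL_0|_K)-\Sw(\cL_0|_{K_v}),
\end{equation}
where $\cL_0|_K$ is the restriction to $T_K$.

\sssec{}\label{swap}
For these purposes we may replace $U$ by $\Spec R_\infty[1/\pi]$. Indeed, by Lemma \ref{lem:purity}, $U$ has the same cohomology as the punctured spectrum of $R_\infty$. Removing $v$ from the latter changes the cohomology by $\RG(K_v,\cL)$, up to a shift. This complex is finite and has Euler characteristic zero.

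\ssec{Tilting}

\sssec{}
Let $\fX$ be the adic generic fiber of the $\pi$-adic completion of $R_\infty\otimes_A\cO_{\tilde K}$. Modulo $\pi$ this ring is $V\otimes_k\cO_{\tilde K}/\pi$, and $V$ is perfect. So $\fX$ is affinoid perfectoid, and its tilt is given by the completed perfection of $V((z))$. The group $\Gamma$ acts $V$-linearly, through its action on $k((z))$. Tilting and completed perfection preserve \'etale and finite \'etale sites \cite[Lemma 15.6]{Sc17}.

For a noetherian ring that is henselian along $\pi$, the algebraic and adic generic fibers have the same cohomology with torsion coefficients \cite[\S3.2]{Hu96}. Apply this at each finite level and pass to the limit, using \cite[Proposition 14.9]{Sc17}. Since $\Gamma$ is a pro-$p$ group, we get
$$H^*(\Spec R_\infty[1/\pi],\cG)=H^*(\fX,\cG)^\Gamma .$$

\sssec{}
At a point of rank one of $\fX$ we have $|t|=|\bar t|$. To see this, note that $t_i\equiv\bar t_i^{\,\sharp}\bmod\pi$, and that $t$ is a unit times an arbitrarily high power of $t_i$ for large $i$. There is one point of rank one with $|t|=0$, and one with $|t|=1$. Their completed residue fields are the completions of $\tilde K$ and $K_v\tilde K$. The complement of their closures tilts to the perfection of the punctured disc
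$$\bD^*=\{0<|z|<1\}\quad\text{over }C.$$
The end $|z|\to1$ corresponds to $T$, and the end $|z|\to0$ to $v$.

\begin{lem}\label{lem:local}
For $c\gg0$, the following hold $\Gamma$-equivariantly.
\begin{enumerate}
\item On $\{|t|\le|\pi|^c\}$, the $G$-torsor is pulled back from its fiber over $T_K$.
\item On $\{0<|Q_y|\le|\pi|^c\}$, it is induced from a Kummer torsor of $Q_y$ under the inertia group at $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q$ be $t$ or $Q_y$. Let $\mathcal A$ be the colimit over $c$ of the henselizations of $R_\infty[q/\pi^c]$ along $\pi$. The ideal $q\mathcal A[1/\pi]$ is contained in $\pi\mathcal A$, so it is henselian. Thus $\mathcal A[1/\pi]$ is henselian along $q$, with quotient $R_\infty[1/\pi]/q$.

For $q=t$ the reduced quotient is $K$, so (1) holds over $\mathcal A[1/\pi]$. For $q=Q_y$ the quotient is an algebraically closed field. Hence the strict henselization of $D$ at $y$, whose residue characteristic is $0$, maps to $\mathcal A[1/\pi]$, and (2) holds there. Both isomorphisms are defined for some finite $c$. They are $\Gamma$-equivariant because they are defined before the extension to $\tilde K$.
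\end{proof}

\sssec{}
Take $c$ so large that the lemma holds for $c-1$, and that the rational subsets $I_y=\{|Q_y|\le|\pi|^c\}$ are disjoint. They tilt to affinoid domains in $\bD^*$. Let $Y$ be the Berkovich curve $\bD^*\smallsetminus\bigcup I_y$. Let $Z\to Y$ be the tilted $G$-torsor, with its action of $\Pi=G\times\Gamma$. For $E=K$ or $K_v$, let $\Pi_E\subseteq\Pi$ be the image of the absolute Galois group of $E$.

\begin{lem}\label{lem:ends}
The curve $Z$ is wide open, and its ends are of three kinds.
\begin{enumerate}
\item Those over $|z|\to1$ form an orbit $\Pi/\Pi_K$, and $j_\epsilon=-j_K$ on the stabilizer.
\item Those over $|z|\to0$ form an orbit $\Pi/\Pi_{K_v}$, and $j_\epsilon=j_{K_v}$ on the stabilizer.
\item Finitely many abut on the $I_y$. The character $b$ vanishes on their stabilizers.
\end{enumerate}
Moreover, each $\sigma=(g,\gamma)\in\Pi$ with $g\ne1$ satisfies the hypotheses of Lemma \ref{lem:lef}.
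\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:local}(1), the tilted torsor near $|z|=1$ is pulled back from $k((z))$. Its components come from the field of norms $k((s))$. So they are annuli on which $|s|\to1$, and $1/s$ is a coordinate that decreases towards the end.

(2) For large $c'$, the torsor on $\{|z|\le|\bar t|^{c'}\}$ comes from a finite \'etale algebra over $\mathcal B[1/z]$, where $\mathcal B$ is the $z$-adic completion of $V[z/\bar t^{\,c'}]$. There are maps
$$\mathcal B[1/z]\to\kappa((z)),\qquad \mathcal B[1/z]\to C\langle z/\bar t^{\,c'}\rangle[1/z],$$
which agree in $C((z))$. Along the first, the torsor becomes a product of copies of the field of norms $\kappa((s))$. Along the second it gives $Z$ near $z=0$. So $Z$ extends, by normalization, to a smooth curve finite over a disc around $0$. Its complete local fields above $0$ are equivariantly isomorphic to $C((s))$. This gives (2).

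(3) The torsor extends across the boundary of $I_y$. So these ends are finitely many tangent directions at points of type 2 of a larger curve. By Lemma \ref{lem:local}(2), an element that fixes one of them has its $G$-component in an inertia group at $y$.

Each end is thus an annulus. Gluing in discs gives a compact smooth curve, so $Z$ is wide open.

If $\gamma=1$, then $\sigma$ acts freely. If $\gamma\ne1$, then $\gamma(z)-z$ is a nonzero element of $k[[z]]$, so it has no zero in $\bD^*$. Finally, $\gamma(z)-z$ tends to $0$ $z$-adically as $\gamma\to1$. So points of type 2 in $\bD^*$ have open stabilizers, and those of $Z$ have finite orbits.
\end{proof}

\ssec{Conclusion of the proof of Theorem \ref{thm:main}}\label{ssec:end}

\sssec{}
The complement of $Y$ in $\fX$ consists of the closures of the two special points and of the $I_y$. Excision and $\Gamma$-invariants give a long exact sequence
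$$
\cdots\to H^j_c(Y,\cL)^\Gamma\to H^j(\Spec R_\infty[1/\pi],\iota_!\cL)\to H^j(K,\cL)\oplus H^j(K_v,\cL)\oplus\bigoplus_{y\in B}H^j_y(\cL)\to\cdots
$$
Here $H^*_y(\cL)$ is the $\Gamma$-invariant cohomology of $\iota_!\cL$ on the closure of $I_y$. By Lemma \ref{lem:local}(2), it is a cohomological functor of the inertia representation of $\cL$ at $y$. The same sequence exists for every local system trivialized by our torsor.

Since $Z$ is wide open, $\RG_c(Z,\bZ_\ell)$ has finitely generated cohomology. Since $G$ acts freely, it is perfect over $\bZ_\ell[G]$. Hence $H^*_c(Y,\cL)$ is finite.

Apply the sequence to $\Lambda$ and to the $\cK_{y,\psi}$, for which finiteness is known. It shows that $H^*_y(\psi)$ is finite for every constituent $\psi$. So $H^*_y(\cL)$ is finite, and by \ref{swap} so is $\RG(U,\iota_!\cL)$.

\sssec{}
The terms $H^*_y(\cL_0)$ have Euler characteristic zero, since the inertia classes of $\cL_0$ vanish. So do the two Galois cohomology groups. The group $\Gamma$ acts on $\RG_c(Z,\bZ_\ell)$ through a finite $p$-group, so its invariants form a perfect direct summand. The character formula for perfect $\bZ_\ell[G]$-complexes gives
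$$
\chi(U,\iota_!\cL_0)=\int_\Pi b(\sigma)\Tr\big(\sigma,H^*_c(Z,\bQ_\ell)\big)\,d\sigma .
$$
Only elements with $g\neq1$ contribute. By Lemmas \ref{lem:lef} and \ref{lem:ends}, the integral equals
$$
-\int_{\Pi_K}b\,j_K\,d\sigma+\int_{\Pi_{K_v}}b\,j_{K_v}\,d\sigma .
$$
By Lemma \ref{lem:norms}, this is \eqref{eq:goal}. \qed

\ssec{Vanishing cycles in a family}

\sssec{}\label{family}
Let $t:\cX\to\bA^1_S$ be of finite type, $X=t^{-1}(0)$, $x\in X_k$ a closed point, and $\cF\in D^b_c(\cX,\Lambda)$. Assume that $t$ is universally locally acyclic relative to $\cF$ outside a closed subset $N$, and that $x$ is isolated in $N\cap X$. The henselization $N_{(x)}$ is then finite over $D$, of dimension at most $1$. Let $B$ be the set of horizontal points in its image. Given a tower, put
$$M=\cX_{(x)}\times_DU,\qquad\cX_v=\cX\times_{\bA^1_S}S_v .$$
Write $N_{(x)}(\kappa)$ for the set of $\kappa$-points above $\Spec\kappa\to D$.

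\begin{prop}\label{prop:family}
If the tower splits $B$, then $\RG(M,\cF)$ is finite and
\begin{align*}
\chi(M,\cF)-\chi(\cF_x)=\dimtot\Phi_x(\cF|_X)&-\sum_{w\in N_{(x)}(\kappa)}\dimtot\Phi_w(\cF|_{\cX_v})\\
&-\sum_{w\in N_{(x)}(\bar K)}\ord t(w)\cdot\chi\big(\Phi_w(\cF_{\bar K},t)\big).
\end{align*}
Suppose that the tower begins with $t=t_1^{p^m}$, where $m$ is large in terms of the data in \ref{family}. Then, in the first sum, we may replace the map $S_v\to\bA^1_S$ by the Teichm\"uller map $t\mapsto[\bar t]$.
\end{prop}

\begin{proof}
Let $\cG$ be the direct image of $\cF$ under $\cX_{(x)}\to D$. We use \cite[Proposition 2.8]{Sa17}, which rests on \cite{Or06}. It says that $\cG$ is constructible and commutes with base change. It also says that, for a specialization $y\leftarrow y'$, the cone of $\cG_y\to\cG_{y'}$ is the direct sum of the vanishing cycles of $\cF$ at the geometric points of $N_{(x)}$ above $y$. So $\cG$ is lisse on $D^\circ$, $\cG_o=\cF_x$ and $\RG(U,\cG)=\RG(M,\cF)$. The formula is now \eqref{eq:main}, since $\deg y$ is the sum of the valuations of the roots of $Q_y$.

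If $t=t_1^{p^m}$, then $t\equiv[\bar t]\bmod\pi^{m+1}$ in $A_v$. Choose a torsor that trivializes $\cG$ generically. By Krasner's lemma, its pullbacks along the two maps are isomorphic once $m$ exceeds a bound depending only on this torsor. So $a(\cG|_{S_v})$ is the same for both maps.
\end{proof}

\section{The case of a singular total space}\label{sec:A}

Here we prove Theorem \ref{thmA}. Throughout, $\Lambda=\bF_\ell$.

\ssec{Links along a tower}

Let $\cX$ be a deformation of $(X,x)$, and let $N$ be the non-smooth locus of $t$. Fix a tower that splits $B$. The schemes $\cX_i=\cX_{(x)}\times_DD_i$ are complete intersections of dimension $n+2$. They are again henselizations of deformations of $(X,x)$. Put $H=\varinjlim H^{n+2}_x(\cX_i)$.

\begin{lem}\label{lem:links}
The maps $H^{n+2}_x(\cX_i)\to H^{n+2}_x(\cX_{i+1})$ are injective. The reduced cohomology of $M$ is $H$ in degree $n+1$, and vanishes in the other degrees.
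\end{lem}

\begin{proof}
Units of $R_{i+1}$ have $\ell^a$-th roots. So a step factors into one of the form $t=t'^{\ell^a}$ and one of degree prime to $\ell$. The second kind is injective on cohomology, by the trace map. For the first, let $\nu:\cX'\to\cX_i$ be the covering, and let $\iota'$ be the inclusion of $M_i=\cX_i\smallsetminus V(t)$. Then $\nu_*\Lambda/\Lambda$ is an iterated extension of copies of $\iota'_!\Lambda$. By (G2), $H^n_x(X)=0$ and $H^{n+1}_x(\cX_i)=0$. Hence $H^{n+1}_x(\cX_i,\iota'_!\Lambda)=0$, which gives injectivity.

Lemma \ref{lem:purity}, applied to the link of $\cX$, gives $\tilde H^j(M)=\varinjlim H^{j+1}_x(\cX_i)$. This vanishes for $j\le n$ by (G2). Also $H^j(M)=\varinjlim H^j(M_i)$ vanishes for $j>n+2$ by (G3).

For $j=n+2$, choose compatible $\ell$-power roots of $t_i$ in $R_\infty$. They define a $\bZ_\ell$-cover $M'_i\to M_i$ and a map $M\to M_i'$. This map is a limit of finite flat maps of degree prime to $\ell$. So $H^{n+2}(M_i')$ injects into $H^{n+2}(M)$, which is finite by Proposition \ref{prop:family}. Its $\bZ_\ell$-coinvariants inject into $H^{n+3}(M_i)=0$. As $\bZ_\ell$ acts unipotently, $H^{n+2}(M'_i)=0$. Thus every map $H^{n+2}(M_i)\to H^{n+2}(M)$ is zero.
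\end{proof}

\begin{prop}\label{prop:defect}
Let $\mu_w\geq0$ be the Milnor number of the isolated complete intersection singularity $(\cX_{\bar K},w)$, which is $0$ at a smooth point. Then
\begin{equation}\label{eq:defect}
\delta(X,x)=\dim H+\sum_{w\in N_{(x)}(\kappa)}\delta(\cX_v,w)+\sum_{w\in N_{(x)}(\bar K)}\ord t(w)\cdot\mu_w .
\end{equation}
\end{prop}

\begin{proof}
Write $\cX$ locally as the zero locus of $r$ equations in a smooth $\bA^1_S$-scheme. Let $\mathcal T$ be the cokernel of the relative Jacobian matrix $\cO_\cX^{n+r}\to\cO_\cX^r$. It commutes with base change, and its restriction to $X$ has length $\mu(X,x)$. If it is nonzero, its support $N$ has the expected codimension $n+1$, so $\mathcal T$ is Cohen--Macaulay of dimension $1$ \cite{BR}. Computing the multiplicity of $t$ on $\mathcal T$ gives
$$
\mu(X,x)=\sum_{w\in N_{(x)}(\kappa)}\mu(\cX_v,w)+\sum_{w\in N_{(x)}(\bar K)}\ord t(w)\cdot\length(\mathcal T_{\bar K})_w .
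$$
The last length is also the colength of the ideal of maximal minors \cite{BR}. By the L\^e--Greuel formula in characteristic $0$ \cite[\S5]{Lo}, it equals $\mu_w+(-1)^n\chi(\Phi_w(\Lambda,t))$. Now multiply the formula of Proposition \ref{prop:family} by $(-1)^n$ and subtract it. Its left side becomes $-\dim H$, by Lemma \ref{lem:links}.
\end{proof}

\ssec{Proof of Theorem \ref{thmA}}

\sssec{}
Write $X=V(f_1,\dots,f_r)$ locally in $\bA^{n+r}_S$. Consider the deformation $f_i+tg_i=0$, where the $g_i$ are general affine linear functions. By Bertini's theorem over $k$, the fiber over the generic point of $\bA^1_k$ is smooth. By Bertini's theorem over $K$, the total space $\cX_K$ is smooth. Both conditions can be met at once, because each residue class of coefficients is Zariski dense over $K$.

For this deformation, both sums in \eqref{eq:defect} vanish. So $\delta(X,x)=\dim H$, which equals $\dim H^{n+2}_x(\cX_i)$ for large $i$. In particular $\delta\ge0$, for every singularity over every base of our type.

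For an arbitrary deformation, all terms of \eqref{eq:defect} are therefore nonnegative. By Lemma \ref{lem:links},
$$\dim H^{n+2}_x(\cX)\le\dim H\le\delta(X,x).$$
This proves the formula. If $X$ is regular, then $H=0$ by Lemma \ref{lem:purity}, so $\delta(X,x)=0$.

\sssec{}
Call a hypersurface point \emph{ordinary of multiplicity $m$} if its initial form has degree $m$ and defines a smooth hypersurface $E\subset\bP^{n+1}_k$, transversal to the hyperplane $\pi=0$. Such points exist for all $m$, $n$ and $p$. We claim that they have $\delta=(m-1)^{n+2}$.

By Euler's identity, the initial form and its partial derivatives in the $n+1$ relative coordinates have no common zero in $\bP^{n+1}_k$. So $\mu=m(m-1)^{n+1}$. The blow-up of the point is semistable along $E$, with double locus $E\cap\{\pi=0\}$. So the monodromy is unipotent, and
$$\dimtot\Phi_x=\chi(E\smallsetminus\{\pi=0\})-1=(-1)^n(m-1)^{n+1}.$$
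The claim follows.

\sssec{}
Now suppose that $f_r\in\fm_x^m$, and choose \'etale coordinates $x_j$ centered at $x$. Deform to $f_i+tg_i=0$. For $i<r$, take for $g_i$ a general linear form in the $x_j$. Take for $g_r$ a general form of degree $m$ in $\pi$ and the $x_j$. At the origin of $\cX_v$, the first $r-1$ equations define a smooth $S_v$-scheme. In it, the last equation has an ordinary point of multiplicity $m$. So \eqref{eq:defect} gives $\delta(X,x)\ge(m-1)^{n+2}$, which proves (2).

If $X$ is not regular, then $f_r\in\fm_x^2$ after a linear change of the equations. So $\delta(X,x)\ge1$, which completes the proof of (1). \qed

\section{The case of arbitrary coefficients}\label{sec:B}

Here we prove Theorem \ref{thmB}. As in \cite{Sa17}, the multiplicities are obtained by comparing different points of one family.

\ssec{Definitions}\label{ssec:defs}

\sssec{}
Over $K$, we have the singular support $\SSup(\cF_K)$ and the cycle $\CC(\cF_K)$, both of dimension $d$. We use three facts, with the sign conventions of \cite{Sa17}.
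\begin{itemize}
\item Morphisms transversal to $\SSup(\cF_K)$ are universally locally acyclic \cite{Be}.
\item At an isolated characteristic point $w$ of a function $h$, we have $-\chi(\Phi_w)=(\CC\cdot dh)_w$ \cite[Theorem 5.9]{Sa17}.
\item Restriction to a properly transversal smooth subvariety of codimension $c$ transforms $\CC$ into $(-1)^c$ times the image of its restriction \cite[Theorem 7.6]{Sa17}.
\end{itemize}

\sssec{}
The rule $(\xi,\lambda)\mapsto\sum\lambda_i\xi_i$ defines a smooth map $\mathrm{ev}$ from $J_K\times\bP^{r-1}$ to the twist of $T^*P_K$ by $\cO(1)$. Conical cycles pull back along it. With $\mathrm{pr}$ the projection to $J_K$, put
$$
\Sigma_K=\mathrm{pr}\big(\mathrm{ev}^{-1}\SSup(\cF_K)\big),\qquad
\CC_r(\cF_K)=(-1)^{r-1}\mathrm{pr}_*\mathrm{ev}^*\CC(\cF_K).
$$
All components of $\Sigma_K$ have codimension at least $d+1-r$.

Consider the closed $\mathrm{GL}_r$-stable subsets $\Sigma'\subseteq J$ that contain $\Sigma_K$ and have the following property: every map $h$ from an open subset of $P$ to $\bA^r_S$ is universally locally acyclic relative to $\cF$ outside $dh^{-1}(\Sigma')$. One of them is $\Sigma_K\cup J_k$, and they are stable under intersection. We let $\Sigma$ be the smallest one.

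\sssec{}
Saito's bundle $FT^*P$ on $P_k$ has as fiber at a closed point the Frobenius twist of $\fm_x/\fm_x^2$ \cite{Sa22}. It has the Frobenius twist of $T^*P_k$ as a quotient. Let $\Xi\subseteq FT^*P$ be closed and conical. A morphism $u:W\to P$ of regular schemes is \emph{$\Xi$-transversal} if pullback along $u$ kills no nonzero element of $\Xi$. This is an open condition on $W_k$. We use only the following property of a micro-support $\Xi$ of $\cF$. Every separated $\Xi$-transversal morphism of finite type is \emph{$\cF$-transversal} near $W_k$, which means that $u^*\cF\otimes u^!\Lambda\simeq u^!\cF$.

Thus condition (i) of \ref{tests} says that the $f_i$ are independent in $\fm_x/\fm_x^2$, and that their span meets some micro-support at most in $0$. The points $df(x)$ arising from such pairs are the closed points of an open subset $\Omega\subseteq J_k$, because a surjection of vector bundles is an open map.

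\sssec{}
The image of $df|_X$ is cut out in $J$ by a regular sequence of length $r+rd$. So, for a test, every component of $\Sigma$ through $df(x)$ has codimension at least $d+1-r$. The intersection number in \eqref{eq:B} is the multiplicity of this sequence. By $\mathrm{GL}_r$-stability, it depends only on $X$.

\ssec{Simple tests}

Assume for now that $P$ is closed in an affine space. The polynomials of degree at most $3$ then separate $1$-jets at any two distinct geometric points of a fiber. Let $P_a$ be the image of $\Sigma_a$ in $P$. A test is \emph{simple of type $a$} if $\Sigma_a$ is the only component of $\Sigma$ through $df(x)$.

\begin{lem}\label{lem:simple}
\emph{(1)} If $(f,x)$ is a test with $df(x)\in\Sigma_a$, then $P_a\not\subseteq V(f)$.

\emph{(2)} At a general closed point of $P_a$ there is a simple test of type $a$. Its equations can be chosen not to vanish at any given finite set of other closed points.
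\end{lem}

\begin{proof}
(1) Otherwise $\Sigma_a\cap df(X)$ would be cut out in $\Sigma_a$ by $rd$ equations. It would have dimension at least $r$, against (ii).

(2) Choose a closed point $(w,\xi)\in\Sigma_a\cap\Omega$ on no other component of $\Sigma$. Let $f$ be general modulo $\pi$ among tuples of degree at most $3$ with $f(w)=0$ and $df(w)=\xi$. By adding multiples of $\pi$, we can arrange (i). At other points of $P_k$ the $1$-jet of $f$ is arbitrary, and the conditions $f=0$ and $df\in\Sigma_a$ have codimension $r+(d-r)=d$. So they define a finite set, which gives (ii).
\end{proof}

\ssec{Several tests in one family}

\begin{prop}\label{prop:several}
Let $(f^\alpha,x_\alpha)$ be finitely many tests, given by functions on $P$. Suppose that $f^\alpha_i(x_\beta)\ne0$ for all $i$ and all $\alpha\ne\beta$. Then there are rational numbers $m_a$ for which \eqref{eq:B} holds for all these tests.
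\end{prop}

\begin{proof}
We divide the proof into four steps.

\emph{Step 1: the family.} Put $\varphi_i=\prod_\alpha f_i^\alpha$ and $h_i=\varphi_i/g_i$, where the $g_i$ are general polynomials of degree at most $3$. On $\{\prod g_i\ne0\}$, define
$$\cX=\{h_1=\dots=h_r\},\qquad t=h_r|_\cX,\qquad N=\cX\cap dh^{-1}(\Sigma).$$
The map $t$ is the base change of $h$ along the diagonal $\bA^1_S\to\bA^r_S$. So it is universally locally acyclic outside $N$. Near $x_\alpha$, its zero fiber is $X_\alpha=V(f^\alpha)$, and $x_\alpha$ is isolated in $N\cap X_\alpha$. We are therefore in the situation of \ref{family} at each $x_\alpha$.

Where $t\ne0$, the functions $1/h_i=g_i/\varphi_i$ have arbitrary $1$-jets at any two points as $g$ varies, and $dh=-t^2\,d(1/h)$ on $\cX$. For general $g$, dimension counts give the following on the locus $t\neq0$.
\begin{itemize}
\item[(a)] $\cX_K$ is smooth and properly transversal to $\SSup(\cF_K)$.
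\item[(b)] A given closed subset of $J_k$ of codimension $>d-r$ has finite preimage in $\cX_k$.
\item[(c)] The preimage $N_a$ of $\Sigma_a$ is empty or an irreducible curve.
\end{itemize}
To see the irreducibility in (c), consider the triples $(w,w',g)$ with $w\ne w'$ both in $N_a$. They form an affine bundle over an open subset of $(\Sigma_a\times\mathbb G_m)^2$, so they form an irreducible variety. Hence, for generic $g$, the square of the curve $N_a$ is irreducible. This forces $N_a$ to be geometrically irreducible.

Apply (b) to the special fibers of the horizontal components of $\Sigma$, to the vertical components of codimension $>d+1-r$, and to the intersections of distinct $\Sigma_a$. We find that the vertical curves of $N$ through $x_\alpha$ are the closures of the $N_a$ with $df^\alpha(x_\alpha)\in\Sigma_a$, and that these are distinct. We also find that $\overline{\CC_r(\cF_K)}\cdot dh|_\cX$ is a horizontal $1$-cycle near $x_\alpha$.

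Fix a tower as in the second part of Proposition \ref{prop:family}, for all the $x_\alpha$ at once. It exists by Lemma \ref{lem:split}. We drop the index $\alpha$.

\emph{Step 2: $\RG(M,\cF)=\cF_x$.} The scheme $\cX_i=\cX\times_{\bA^1_S}D_i$ is regular at $x$, because its divisor $X=V(t_i)$ is. An element of $\fm_x/\fm_x^2$ that dies on $\cX_i$ also dies on $X$. So $X$ and a finite type model of $\cX_i$ are both $\Xi$-transversal near $x$, hence $\cF$-transversal. By \cite[\S1.1]{Sa22}, the immersion $X\to\cX_i$ is then transversal to the pullback of $\cF$. Equivalently,
$$\cF_x\otimes\RG(M_i)\simeq\RG(M_i,\cF),\qquad M_i=(\cX_i)_{(x)}\smallsetminus X.$$
Pass to the colimit and apply Lemma \ref{lem:purity}.

\emph{Step 3: the horizontal terms.} Let $w\in N_{(x)}(\bar K)$. The preimage in $T^*P_K|_\cX$ of the section $dt$ consists of the covectors $\sum\lambda_i\,dh_i$ with $\sum\lambda_i=1$. By (a), no such combination with $\lambda\neq0$ and $\sum\lambda_i=0$ lies in $\SSup(\cF_K)$. So the restriction formula, the Milnor formula over $\bar K$ and the projection formula give
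$$-\chi\big(\Phi_w(\cF|_{\cX_{\bar K}},t)\big)=\big(\CC_r(\cF_K)\cdot dh|_\cX\big)_w .$$
Multiply by $\ord t(w)$ and sum over $w$. The result is the intersection number at $x$ of $V(t)$ with the horizontal cycle of Step 1. By associativity, this is $(\overline{\CC_r(\cF_K)}\cdot df|_X)_x$.

\emph{Step 4: the vertical terms.} Use the Teichm\"uller map in Proposition \ref{prop:family}. The automorphisms of $\kappa$ over $k(\bar t)$ act on $A_v$ and fix $[\bar t]$. By (c), they act transitively on the $\kappa$-points of $N_a$ above $\bar t$. So the vanishing cycles have the same total dimension $d_a$ at all these points.

Let $q_a$ be the inseparable degree of $t$ on $N_a$. Let $n_a>0$ be the multiplicity of $N_a$ in $\Sigma_a\cdot dh|_\cX$. The number of $\kappa$-points of $N_a$ in $N_{(x)}(\kappa)$ is
$$\frac{(\overline{N_a}\cdot V(t))_x}{q_a}=\frac{(\Sigma_a\cdot df|_X)_x}{q_an_a}.$$
None of $d_a$, $q_a$, $n_a$ depends on $\alpha$. Proposition \ref{prop:family} and Steps 2 and 3 now give \eqref{eq:B}, with $m_a=-d_a/(q_an_a)$.
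\end{proof}

\ssec{Proof of Theorem \ref{thmB}}

\sssec{}
Suppose first that $P$ is affine, so that every test can be given by global equations. For a simple test of type $a$, formula \eqref{eq:B} determines $m_a$. This proves uniqueness.

Take two simple tests of type $a$. By Lemma \ref{lem:simple}(1), after linear changes of their equations, none of these equations vanishes identically on $P_a$. By Lemma \ref{lem:simple}(2), there is a third simple test of type $a$ to which Proposition \ref{prop:several} applies together with either of the first two. So all simple tests of type $a$ give the same number. We take it as the definition of $m_a$.

Now let $(f,x)$ be any test. In the same way, choose a simple test of type $a$ for each $\Sigma_a$ through $df(x)$, so that Proposition \ref{prop:several} applies to all of them together with $(f,x)$. The numbers it provides must be the $m_a$. Hence \eqref{eq:B} holds.

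For general $P$, the numbers $m_a$ obtained on two affine open subsets meeting $P_a$ agree. Indeed, both can be computed by one simple test in their intersection. \qed

\sssec{}\label{example}
For $\cF=\Lambda$, the cycle $\CC_r(\cF)$ is $(-1)^{d-r+1}$ times the locus of dependent tuples, and \eqref{eq:B} is Deligne's formula.

For an example with a vertical part, suppose that $K$ and $\Lambda$ contain the $p$-th roots of unity. Let $P=\mathbb G_m$, with coordinate $u$. Let $\cF$ be the extension by zero of a nontrivial Kummer sheaf of order $p$ on $P_K$. It is a direct summand of the direct image of $\Lambda$ under $u\mapsto u^p$. By \cite[\S1.1]{Sa22}, it is micro-supported on the line bundle spanned at $c\in k^\times$ by $u-[c]$. So the section $u=1+\pi$ is a test. The Kummer character of $1+\pi$ has Artin conductor $p\ord(p)/(p-1)$. Hence
$$\CC_1(\cF)=-[\text{zero section}]-\frac{p\ord(p)}{p-1}\,[T^*P_k].$$

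\begin{thebibliography}{SGA7}
\bibitem[BPR]{BPR} M.~Baker, S.~Payne, J.~Rabinoff, \emph{On the structure of non-archimedean analytic curves}, Contemp. Math. 605 (2013).
\bibitem[Be]{Be} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).
\bibitem[BP22]{BP22} D.~Beraldo, M.~Pippi, \emph{Non-commutative intersection theory and unipotent Deligne--Milnor formula}, arXiv:2211.11717.
\bibitem[BP24]{BP24} D.~Beraldo, M.~Pippi, \emph{Proof of the Deligne--Milnor conjecture}, arXiv:2410.02327.
\bibitem[Bl]{Bl} S.~Bloch, \emph{Cycles on arithmetic schemes and Euler characteristics of curves}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[BR]{BR} D.~Buchsbaum, D.~Rim, \emph{A generalized Koszul complex II}, Trans. Amer. Math. Soc. 111 (1964).
\bibitem[\v CS]{CS} K.~\v Cesnavi\v cius, P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. 199 (2024).
\bibitem[FF]{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
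\bibitem[Hu96]{Hu96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.
\bibitem[Hu01]{Hu01} R.~Huber, \emph{Swan representations associated with rigid analytic curves}, J. reine angew. Math. 537 (2001).
\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem[KS]{KS} K.~Kato, T.~Saito, \emph{Ramification theory for varieties over a local field}, Publ. Math. IH\'ES 117 (2013).
\bibitem[La]{La} G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).
\bibitem[Lo]{Lo} E.~Looijenga, \emph{Isolated singular points on complete intersections}, LMS Lecture Note Series 77, 1984.
\bibitem[Oo]{Oo} R.~Ooe, \emph{F-characteristic cycle of a rank one sheaf on an arithmetic surface}, preprint.
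\bibitem[Or03]{Or03} F.~Orgogozo, \emph{Conjecture de Bloch et nombres de Milnor}, Ann. Inst. Fourier 53 (2003).
\bibitem[Or06]{Or06} F.~Orgogozo, \emph{Modifications et cycles proches sur une base g\'en\'erale}, Int. Math. Res. Not. (2006).
\bibitem[Sa17]{Sa17} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).
\bibitem[Sa22]{Sa22} T.~Saito, \emph{Cotangent bundle and micro-supports in mixed characteristic case}, Algebra Number Theory 16 (2022).
\bibitem[Sc12]{Sc12} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
\bibitem[Sc17]{Sc17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[SGA7]{SGA7} P.~Deligne, N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.
\bibitem[Wi]{Wi} J.-P.~Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).
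\end{thebibliography}

\end{document}
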